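\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\def\E{{\bf E}}
\def\Pr{\mbox{{\bf Pr}}}
\def\whp{{\bf whp}}
\def\qs{{\bf qs}}
\def\one{{\bf 1}}
\def\negl{\mathrm{negl}}
\def\cost{\mathrm{cost}}
\def\e{\epsilon}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\proofstart}{\noindent{\bf Proof\hspace{2em}}}
\newcommand{\proofend}{\hspace*{\fill}\mbox{$\Box$}\medskip}

\begin{document}
\title{{\bf Decomposing Sparse Pseudo-Random Hypergraphs into Perfect Matchings}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A 1-factorization of a $k$-uniform hypergraph on $n$ vertices is a partition of its edges into perfect matchings. It can exist only if the hypergraph is regular and $k$ divides $n$. We prove that for pseudo-random hypergraphs these two conditions are sufficient. We require only that the normalized second eigenvalue of the co-degree matrix and the normalized discrepancy be at most $(\log n)^{-C}$, where $C=C(k)$. The result applies at all densities down to polylogarithmic degree, and to hypergraphs of large girth. In particular, every large Steiner system of small discrepancy is resolvable if its block size divides its order. The proof uses no absorbers.
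\end{abstract}

\section{Introduction}
Baranyai \cite{Bar} proved that the complete $k$-uniform hypergraph on $n$ vertices has a {\em 1-factorization}, i.e., a partition of its edges into perfect matchings, whenever $k$ divides $n$. It is natural to ask how much of this survives when the hypergraph is sparse and we only know that its edges are evenly distributed.

Frieze and Krivelevich \cite{FK} gave an approximate answer. They packed almost all edges of random and pseudo-random hypergraphs into Hamilton cycles of type $\ell$, for $k/2\le \ell\le k$, where the case $\ell=k$ is that of perfect matchings. Smaller $\ell$ were treated in \cite{FKL,BF}. Their theorem on matchings in pseudo-random hypergraphs needs density at least $n^{-1/4}$. They point to Baranyai's theorem as its exact counterpart, and they ask for weaker density assumptions.

Sparseness and exactness have since been pursued largely separately. A random hypergraph of polylogarithmic degree has a perfect matching by the theorem of Johansson, Kahn and Vu \cite{JKV}, and it has almost optimal packings \cite{FV,FLMN}. These proofs rely on true randomness. For pseudo-random hypergraphs, Lenz and Mubayi \cite{LM} and H\`an, Han and Morris \cite{HHM} find a single perfect matching, under conditions which force the degree to be polynomial in $n$.

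As for exact results, Ferber and Jain \cite{FJ} found 1-factorizations of sparse pseudo-random {\em graphs}. For $k\ge 3$, Cheng, Glock and Lane \cite{CGL} treated regular hypergraphs of minimum $(k-1)$-degree $(1/2+o(1))n$, and Hamilton decompositions of very dense hypergraphs appear in \cite{HHD,HOP}. Bowtell and Montgomery \cite{BM} decomposed random Latin squares into transversals. Random Steiner triple systems are resolved in \cite{HZ,RS}, and \cite{CFSS} determines the chromatic index of random 3-uniform hypergraphs of density between $n^{-2/3-1/200}$ and $0.99$. Closest to the present work is a general criterion of Hou and Zhang \cite{HZ} for a regular hypergraph to have a 1-factorization. It requires degree $\Omega(n)$ and many switching gadgets of bounded size between any two vertices. A sparse pseudo-random hypergraph may contain no such gadget at all.

Here we obtain an exact result which holds down to polylogarithmic degree. Let $H$ be a $k$-uniform hypergraph on $V=[n]$, identified with its edge set. We write $d_H(v)$ for degrees, $d_H(u,v)$ for co-degrees and $d(H)>0$ for the average degree. Put $a_H(v_1,\ldots,v_k)=1/((k-1)!\,d(H))$ if $\{v_1,\ldots,v_k\}\in H$, and $a_H(v_1,\ldots,v_k)=0$ otherwise. Let $t_H=a_H-n^{1-k}$, and for vectors $x_1,\ldots,x_k$ indexed by $V$ let
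$$t_H(x_1,\ldots,x_k)=\sum_{v_1,\ldots,v_k}t_H(v_1,\ldots,v_k)\,x_1(v_1)\cdots x_k(v_k).$$
Let $A_H$ be the matrix with zero diagonal and other entries $d_H(u,v)/((k-1)d(H))$. We call $H$ {\em $\e$-pseudo-random} if it has the following properties.
\begin{description}
\item[$P_a$:] $d_H(v)=(1\pm\e)d(H)$ for all $v$.
\item[$P_b$:] The operator norm of $A_H-\frac1n\one\one^T$ is at most $\e$.
\item[$P_c$:] $|t_H(\one_{S_1},\ldots,\one_{S_k})|\le \e n$ for all $S_1,\ldots,S_k\subseteq V$.
\end{description}

\begin{theorem}\label{main}
For every $k\ge3$ there is a constant $C$ such that the following holds for all sufficiently large $n$ divisible by $k$. Every regular $(\log n)^{-C}$-pseudo-random $k$-uniform hypergraph on $n$ vertices has a 1-factorization.
\end{theorem}

\begin{remark}\label{rem}
There is no separate assumption on the degree. Property $P_b$ implies $d(H)\ge 1/(k\e)$ when $\e\ge k/n$, and a union of polylogarithmically many random perfect matchings already satisfies the hypothesis \whp.\footnote{We write \whp\ for ``with probability $1-o(1)$''. A quantity is {\em negligible}, written $\negl$, if it is $O(n^{-K})$ for every constant $K$. An event holds \qs\ (quite surely) if it fails with negligible probability.} Both $P_b$ and $P_c$ hold if the second eigenvalue of Friedman and Wigderson \cite{FW} is at most $\e pn^{k/2}$, where $p=k!|H|/n^k$.
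\end{remark}

In a Steiner system $S(2,k,n)$ all degrees are equal and $P_b$ holds with $\e=1/(n-1)$. This gives a deterministic criterion for resolvability.
\begin{corollary}
For large $n$ divisible by $k$, every Steiner system $S(2,k,n)$ which satisfies $P_c$ with $\e=(\log n)^{-C}$ is resolvable.
\end{corollary}

We deduce Theorem \ref{main} from a statement about edge colourings with prescribed palettes. Throughout, $k$ is fixed, implied constants may depend on $k$, $n$ is large, and
$$\rho=(\log n)^{-6k},\quad \eta=\rho^{100k},\quad \delta=\eta^{100},\quad \xi=\delta^{100k},\quad m=\lceil\log^2n\rceil .$$
Let $\Gamma$ be a set of $q$ colours, and let every vertex have a {\em palette} $P_v\subseteq\Gamma$. The palettes are {\em balanced} if the number of palettes containing any given colour is divisible by $k$. They are {\em $(\alpha,\gamma)$-uniform} for a hypergraph $F$ if
\begin{description}
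\item[$U_a$:] $|\bigcap_{v\in e}P_v|=(\alpha^k\pm\gamma)q$ for all $e\in F$.
\item[$U_b$:] For every vertex $v$, every set $S$ of three colours and all $S_2,\ldots,S_k\subseteq S$,
$$\sum_{v_2,\ldots,v_k:\ P_{v_i}\cap S=S_i}a_F(v,v_2,\ldots,v_k)=\prod_{i=2}^k\alpha^{|S_i|}(1-\alpha)^{3-|S_i|}\pm\gamma.$$
\end{description}
If $F$ is $\gamma$-pseudo-random, then averaging $U_b$ over $v$ shows that any $j\le3$ colours lie together in $(\alpha^j\pm O(\gamma))n$ palettes.

\begin{theorem}\label{pal}
Let $G$ be $\xi^{20}$-pseudo-random and let $q\le\xi^{-200}$. Suppose that the palettes $P_v$ are balanced, that $|P_v|=d_G(v)$ for all $v$, and that they are $(\alpha_0,\xi^{20})$-uniform for $G$ with $\alpha_0\in\{1/2,1\}$. Then $G$ has a proper edge colouring in which the set of colours at each vertex $v$ is exactly $P_v$.
\end{theorem}

Besides standard concentration inequalities we use two main tools. The first is due to Molloy and Reed \cite{MR}: a hypergraph of fixed uniformity $r$, with degrees at most $\Delta$ and co-degrees at most $\gamma\Delta$, $\gamma=o(1)$, has chromatic index at most
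\begin{equation}\label{MR}
\bigl(1+O(\gamma^{1/r}\log^4(1/\gamma))\bigr)\Delta .
\end{equation}
The second is the logarithmic Sobolev inequality for random transpositions, see Lee and Yau \cite{LY}. If $f\ge0$ is a function of a uniformly random subset, of given size, of an $N$-set, then
\begin{equation}\label{LSI}
\E f\log\frac{f}{\E f}\le O\Bigl(\frac{\log N}{N}\Bigr)\sum_\tau\E\bigl(\sqrt f-\sqrt{f\circ\tau}\bigr)^2\le O\Bigl(\frac{\log N}{N}\Bigr)\sum_\tau\E|f-f\circ\tau|,
\end{equation}
where $\tau$ runs over the transpositions of the $N$-set.

The idea behind Theorem \ref{pal} is as follows. Split $G$ into two halves, and split each palette at random between them. If each half can be coloured for more than half of the balanced splits, then some split works for both. We build a half edge by edge, and follow $\Psi$, which is roughly minus the logarithm of the probability that random palettes can be coloured. An isoperimetric inequality shows that $\Psi$ decays exponentially. The natural rate of decay is far too slow. We therefore confine each random palette to a set which is only slightly larger than it, and enlarge these sets from time to time. Confinement multiplies the rate by about $1/\rho$, while by Jensen's inequality enlargement costs nothing.

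Some ingredients have predecessors. The logarithm of a count is followed along a random edge process in \cite{JKV}. Logarithmically many rounds of sprinkling, each shrinking an error, are used in \cite{ALWZ,FKNP}. Our row by row entropy decomposition is in the spirit of Lu and Yau \cite{LuY}, and the operator in Lemma \ref{shift} is a relative of the Kikuchi matrices of \cite{WEM}.

Section \ref{secsmall} proves Theorem \ref{pal} subject to one lemma, whose proof occupies Section \ref{secdrift}. Theorem \ref{main} is derived in Section \ref{seclarge}, and we end with some open problems.

\section{Hypergraphs of polylogarithmic degree}\label{secsmall}
We begin with two consequences of pseudo-randomness.
\begin{lemma}\label{basic}
Let $H$ be $\gamma$-pseudo-random, with $\gamma\le1$ and $d=d(H)$.

(a) For all complex vectors, $|t_H(x_1,\ldots,x_k)|\le O(\gamma^{1/3})\|x_1\|_2\|x_2\|_2\prod_{i\ge3}\|x_i\|_\infty$.

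(b) Let $pd\ge\log^3n$. If we keep each edge independently with probability $p$, or keep a random set of $p|H|$ edges, then \qs\ the result is $O(\gamma+\log n/\sqrt{pd})$-pseudo-random.
\end{lemma}
\proofstart
(a) We may assume that the vectors are real and all the norms are 1. For $i=1,2$ write $x_i=x_i'+x_i''$, where $x_i'$ consists of the entries of modulus at most $\gamma^{-1/3}n^{-1/2}$. By $P_c$, the term with $x_1',x_2'$ is $O(\gamma^{1/3})$. The support of $x_i''$ has size at most $\gamma^{2/3}n$, so $\|x_i''\|_1\le\gamma^{1/3}n^{1/2}$. Each of the other three terms, with first arguments $y_1,y_2$ say, is at most $|y_1|^T(A_H+\frac1n\one\one^T)|y_2|\le\gamma+2\gamma^{1/3}$ by $P_b$.

(b) Properties $P_a$ and $P_c$ follow from Bernstein's inequality and union bounds over $n$ vertices and $2^{kn}$ choices of sets. For $P_b$ we use the matrix version \cite{Tr}: a sum of independent centred symmetric $n\times n$ matrices $X_e$, with $\|X_e\|\le b$ and $\|\sum\E X_e^2\|\le b$, has norm above $t\le1$ with probability at most $2ne^{-t^2/(3b)}$. In our case $b=O(1/(pd))$. Fixing the number of edges multiplies the failure probability by only $n^{O(1)}$.
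\proofend

Now let $G$ and $P$ be as in Theorem \ref{pal}. Then $|P_v|=(\alpha_0\pm O(\xi^{20}))q$, and $q\ge\xi^{-19}$ by Remark \ref{rem}.

A {\em setting} is a pair $(L,Q)$, where $L\subseteq G$ and the sets $Q_v\subseteq P_v$ have a common size $\alpha q$. Put
$$R=G\setminus L,\qquad \beta=d(L)/q,\qquad \theta=\alpha-\beta .$$
The setting is {\em good} if $|G|/5\le|L|\le3|G|/5$, $\rho\le\theta\le3\rho$, both $L$ and $R$ are $\xi^4$-pseudo-random, and $Q$ is $(\alpha,\xi)$-uniform for both. In this case $\beta\ge1/11$, and for $F\in\{L,R\}$ Lemma \ref{basic} gives
\begin{equation}\label{mix}
|t_F(x_1,\ldots,x_k)|\le \xi\|x_1\|_2\|x_2\|_2\prod_{i\ge3}\|x_i\|_\infty .
\end{equation}

A {\em state} is a family $C=(C_v)$ with $C_v\subseteq Q_v$ and $|C_v|=d_L(v)$. The colours in $C_v$ are {\em used} at $v$, and those in $Q_v\setminus C_v$ are {\em holes} at $v$. In a good setting each vertex has $(\theta\pm\xi)q$ holes. We picture a state as a matrix with a row for each vertex and a column for each colour. Its {\em count vector} is $\sum_v\one_{C_v}$ modulo $k$, so the balanced states are those with count vector zero. Let $\nu_0$ be the uniform distribution on all states, with expectation $\E_0$, and let $\nu$ be the uniform distribution on balanced states.

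Call $J\subseteq V$ {\em rich} if any two colours lie together in at least $q^{3/2}$ of the sets $Q_v$, $v\in J$. In a good setting a random set of $q^2$ vertices is \qs\ rich.
\begin{lemma}\label{class}
Suppose that every row has at least $\rho q/2$ used colours and at least $\rho q/2$ holes. Let $J$ be obtained from a rich set by deleting at most $k$ vertices. Under $\nu_0$, conditionally on the rows outside $J$, the count vector takes each of the $k^{q-1}$ values with coordinate sum zero with probability $(1+\negl)k^{1-q}$. In particular, the laws of the rows outside $J$ under $\nu$ and $\nu_0$ agree up to a factor $1+\negl$.
\end{lemma}
\proofstart
Apply Fourier inversion on ${\mathbb Z}_k^q$. The $k$ characters which are constant on the colours give the main term. Any other character differs on some two colours $c,c'$. If $c,c'\in Q_v$, then exactly one of them is used at $v$ with probability $\Omega(\rho^2)$, and interchanging them preserves the law of the row. So row $v$ contributes a factor of modulus $1-\Omega(\rho^2)$. The relative error is at most $k^q\exp\{-\Omega(\rho^2q^{3/2})\}=\negl$. Note that the sets $Q_v$ need not have equal sizes for this argument.
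\proofend

A {\em partial colouring} for a state $C$ gives some of the edges $e\in L$ a colour from $\bigcap_{v\in e}C_v$, so that intersecting edges get different colours. The other edges of $L$ are {\em defects}. The cost of the colouring is the number of defects plus $10k^2$ times the number of defects which meet another defect. Let $\cost(C)$ be the minimum cost, and define
$$g(C)=g_L(C)=e^{-m\cdot\cost(C)},\qquad \mu=\E_\nu g,\qquad \Psi=-\log\mu,\qquad \pi=g\nu/\mu .$$
Thus $\pi$ is a probability distribution on balanced states, and $0\le\Psi\le n^2$.

For an edge $e$, let $N_e$ count the colours which are holes at all vertices of $e$, and let $N_e'$ count those which are used at all vertices of $e$. Put
$$x_e=\frac{\E_\pi N_e}{\E_\nu N_e}-1,\quad x_e'=\frac{\E_\pi N'_e}{\E_\nu N'_e}-1,\quad u=\frac1{|R|}\sum_{e\in R}\log(1+x_e),\quad u'=\frac1{|L|}\sum_{e\in L}x_e' .$$
If $e\in L$ and $c$ is used throughout $e$, then deleting $c$ from the rows of $e$ gives a state $C-(e,c)$ for $L-e$. A partial colouring for that state extends to one for $C$ by giving $e$ the colour $c$. Therefore
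$$s(C,e,c)=g_L(C)-g_{L-e}(C-(e,c))\ge0 .$$
Summing over the colours $c$ used throughout $e$, let
$$\sigma_e=\frac{1}{q\mu}\E_\nu\sum_c s(C,e,c),\qquad \sigma=\sum_{e\in L}\sigma_e .$$
The following is proved in Section \ref{secdrift}.
\begin{lemma}\label{drift}
In every good setting, $|\log(1+x_e)|=O(m)$ for all $e\in R$, $|u|\le5\eta$, and
$$u-u'+\frac{\sigma}{|L|}\ge\frac{\log^2n}{|G|}\,\Psi-\negl .$$
\end{lemma}

Given this lemma, Theorem \ref{pal} is obtained in the following steps.
\begin{description}
\item[$A_1$:] Order the edges of $G$, and the colours of each $P_v$, independently at random. The sets $L$ and $Q_v$ will be initial segments. Start with $|L|=\lfloor|G|/4\rfloor$ and the least $\alpha$ for which $\theta\ge2\rho$. If $\theta\ge3\rho/2$, add the next edge to $L$. Otherwise {\em enlarge} every $Q_v$ by its next $\lfloor\rho q\rfloor$ colours. Continue until $|L|=\lceil|G|/2\rceil$. This schedule is deterministic, it keeps $\rho\le\theta\le3\rho$, and it contains at most $2/\rho$ enlargements.

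\item[$A_2$:] All settings which occur are \qs\ good. Indeed, let $F\in\{L,R\}$. Lemma \ref{basic}(b) gives pseudo-randomness, and by Chernoff bounds $P$ is \qs\ $(\alpha_0,\xi^8)$-uniform for $F$. Given such an $F$, the quantities in $U_a$ and $U_b$ for $Q$ have the right means up to $O(\xi^4)q$ and $O(\xi^4)$ respectively. The former are concentrated by hypergeometric tail bounds. The latter are concentrated by the Azuma--Hoeffding inequality, because changing $Q_w$ changes the sum by $O(A_F(v,w))$, and $\sum_wA_F(v,w)^2=O(\xi^8)$ by $P_b$.

We follow the number $\Xi=\E[\one_{\rm good}(\Psi-u)]$ along the schedule.

\item[$A_3$:] Suppose that an edge $e$ is added and that both settings are good. Mark the quantities of the new setting with $+$. Adding $c$ to the rows of $e$ is a bijection from the pairs (balanced state $C$, common hole $c$ of $e$) to the pairs (balanced state $C^+$, colour $c$ used throughout $e$). The average of $g(C)$ over these pairs is $\mu(1+x_e)$, and the average of $g^+(C^+)$ is $\mu^+(1+x_e'^+)$. Their difference is at least $\mu^+\sigma_e^+$, since $N'_e\le q$. Taking logarithms,
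$$\Psi-\log(1+x_e)\ge\Psi^+-x_e'^++\sigma_e^+ .$$
Given the old setting, $e$ is uniform in $R$. Given the new one, it is uniform in $L^+$. All terms are polynomially bounded in good settings, so $A_2$ and Lemma \ref{drift} yield
$$\Xi\ge\Xi^++\frac{\log^2n}{|G|}(\Xi^+-6\eta).$$
That is, $\Xi^+-6\eta\le(\Xi-6\eta)/(1+\log^2n/|G|)$.

\item[$A_4$:] Suppose that $Q$ is enlarged to $Q^+$. Let $z(L,Q)=k^{q-1}\E_0[g\one_{\rm balanced}]$. As $g$ depends only on $L$ and $C$, we have $z(L,Q^+)=\E[z(L,Q)\mid L,Q^+]$. By Lemma \ref{class}, $z=(1+\negl)e^{-\Psi}$ in good settings. Apart from an event of negligible probability, $(L,Q)$ is good with conditional probability $1-\negl$ given $(L,Q^+)$. Discard the other $Q$ and apply Jensen's inequality. This shows that $\E[\one_{\rm good}\Psi]$ grows by at most $\negl$, so $\Xi$ grows by at most $11\eta$.

\item[$A_5$:] When $|L|$ is $\lfloor|G|/2\rfloor$ or $\lceil|G|/2\rceil$ we therefore have
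$$\Xi\le6\eta+22\eta/\rho+n^2e^{-\Omega(\log^2n)}=o(1),$$
and hence $\E[\one_{\rm good}e^{-\Psi}]=1-o(1)$. Given $L$ alone, let the $C_v$ be independent uniform subsets of $P_v$ of sizes $d_L(v)$, and let $p(L)=\Pr(\cost(C)=0)$. Positive cost implies $g\le e^{-m}$, so
$$k^{q-1}p(L)\ge\E[\one_{\rm good}e^{-\Psi}\mid L]-o(1).$$
Thus \whp\ $p(L)\ge0.9k^{1-q}$.

\item[$A_6$:] By $A_5$ we can fix a partition $G=L\cup R$, with all degrees roughly halved, such that $p(L),p(R)\ge0.9k^{1-q}$. Choose $C$ as in $A_5$. Consider the event that $C$ has cost zero for $L$, and the event that $(P_v\setminus C_v)$ has cost zero for $R$. Since $P$ is balanced, each of them implies that $C$ is balanced. By Lemma \ref{class}, with $P$ in place of $Q$, this has probability $(1+\negl)k^{1-q}$. So the two events intersect, and the two colourings together are the colouring required by Theorem \ref{pal}.
\end{description}

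\section{The effect of one edge}\label{secdrift}
This section contains the proof of Lemma \ref{drift}. A good setting is fixed throughout. Parts 1 and 2 show that $\Psi$ is essentially the entropy of $\pi$ relative to $\nu$. Parts 3 and 4 bound this entropy by a small multiple of $\sigma$, and Part 5 does the same for $|L|(u'-u)$.

\medskip\noindent{\bf Part 1:} Typical states.

\begin{lemma}\label{conc}
Let $\Phi$ be a function of the entries (used or hole) at the positions $(v,c)$, $c\in Q_v$. Suppose that changing the entry $(v,c)$ changes $\Phi$ by at most $w_{v,c}$. Then under both $\nu_0$ and $\nu$, for $t\ge0$,
$$\Pr\bigl(\Phi\ge\E_0\Phi+t+2q^2\|w\|_1/n\bigr)\le2\exp\bigl\{-t^2/(18\|w\|_2^2)\bigr\}.$$
\end{lemma}
\proofstart
Under $\nu_0$, expose the entries one at a time. The two conditional laws given the entry $(v,c)$ can be coupled so that they differ in just one more entry, uniformly distributed among the later entries of row $v$. The martingale difference is thus at most $w_{v,c}$ plus the mean of the later weights in that row. By Hardy's inequality these bounds have $\ell_2$-norm at most $3\|w\|_2$, and the Azuma--Hoeffding inequality gives the claim, even without the term $2q^2\|w\|_1/n$. For $\nu$, choose a rich set whose rows have total weight at most $2q^2\|w\|_1/n$. Replace these rows by independent ones and use Lemma \ref{class}.
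\proofend

By $U_a$ and Lemma \ref{class}, under both measures the means of $N_e$ and $N_e'$ are $(1+O(\xi/\theta))\theta^kq$ and $(1+O(\xi))\beta^kq$.

\begin{lemma}\label{apriori}
$\Psi\le\delta^{10}nq$.
\end{lemma}
\proofstart
For a state $C$, form the $(k+1)$-uniform hypergraph with an edge $\{e\}\cup\{(v,c):v\in e\}$ whenever $e\in L$ and $c$ is used throughout $e$. Its matchings are the partial colourings. Its co-degrees are $O(\xi q)$ by $P_b$. By uniformity of $Q$ and Lemma \ref{conc}, under $\nu$ all its degrees are \qs\ $(\beta^k\pm O(\xi^{1/2}))q$. Then (\ref{MR}) provides a matching of size at least $(1-\xi^{1/(k+2)})|L|$. Now use $\Psi\le m\E_\nu\cost$, which is Jensen's inequality.
\proofend

Fix a state and a pair of colours $\{c,c'\}$. The {\em type} of a vertex $v$ records, for each of $c$ and $c'$, whether it is used, a hole, or outside $Q_v$. For a sequence $\tau$ of $k-1$ types, let $p(\tau)$ be the product of their frequencies in $V$. Let $p_F(v,\tau)$ be the sum of $a_F(v,Z)$ over the $(k-1)$-tuples $Z$ with types $\tau$. The triple $(v,\{c,c'\})$ is {\em bad} if $|p_F(v,\tau)-p(\tau)|>\delta$ for some $\tau$ and some $F\in\{L,R\}$.

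An edge $e\in G$ is {\em bad} if $|N_e-\theta^kq|>\eta\theta^kq$. Let $W=W_{cc'}$ be the set of vertices at which one of $c,c'$ is used and the other is a hole. The pair $\{c,c'\}$ is {\em thin} if $|W|\le\theta n/\log n$, and {\em thick} otherwise. A state is {\em typical} if, for a suitable constant $K$,
\begin{description}
\item[$T_a$:] there are at most $\delta^2q\Psi$ bad triples;
\item[$T_b$:] there are at most $\eta^{10}\Psi$ bad edges;
\item[$T_c$:] there are at most $Kq\Psi/(\theta n)$ thin pairs.
\end{description}

\begin{lemma}\label{typ}
Under both $\nu_0$ and $\nu$, the state fails to be typical with probability at most $e^{-\Psi}\negl$. In particular, since $\pi\le e^\Psi\nu$, it is \qs\ typical under $\pi$.
\end{lemma}
\proofstart
$T_a$: Partition the pairs of colours into at most $q$ matchings. Fix one matching, as well as $F$, $\tau$ and the sign of the deviation. It suffices to exclude $b=\lfloor\delta^3\Psi\rfloor+1$ bad triples of this kind. If $B$ is a set of vertices which are bad in this way for one pair, then (\ref{mix}) gives $\delta|B|\le\xi\sqrt{|B|n}$, so $|B|\le\xi^2\delta^{-2}n$.

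Fix $b$ triples obeying this bound for each pair, and let $\Phi$ be the sum of their signed deviations. Uniformity of $Q$ gives $\E_0\Phi=O(\xi b)$. If $c$ lies in a pair with vertex set $B$, we can take $w_{v,c}=k(A_F\one_B)(v)+k|B|/n$. By $P_b$,
$$\sum_vw_{v,c}^2=O(\xi^2|B|+|B|^2/n)=O(\xi^2\delta^{-2}|B|).$$
Also $\|w\|_1=O(b)$. By Lemma \ref{conc}, $\Pr(\Phi>\delta b)\le\exp\{-\Omega(\delta^4\xi^{-2}b)\}$. The sum over at most $(nq)^b$ choices is below $e^{-b/\xi}\le e^{-\Psi}\negl$.

$T_b$: Let $y_c$ be the proportion of vertices at which $c$ is a hole, and $y_{cc'}$ the proportion at which both $c$ and $c'$ are holes. The average of $|y_c-\theta|+|y_{cc'}-\theta^2|$ over $c\ne c'$ has $\nu_0$-mean $O(\xi)$. By Lemma \ref{conc} it exceeds $\delta$ with probability $\exp\{-\Omega(\delta^2nq)\}$, which is small enough by Lemma \ref{apriori}. Assume that it is at most $\delta$, and that $T_a$ holds.

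Call $v$ {\em heavy} if it lies in more than $\delta q^2$ bad triples. At most $\delta\Psi$ edges contain a heavy vertex. Suppose that $v$ is not heavy. For $e\ni v$, let $X_{e,c}$ indicate that $c$ is a hole throughout $e-v$. Then
$$\sum_{e\ni v}\bigl(N_e-\theta^{k-1}|Q_v\setminus C_v|\bigr)^2\le\sum_{c,c'}\Bigl|\sum_{e\ni v}(X_{e,c}-\theta^{k-1})(X_{e,c'}-\theta^{k-1})\Bigr|=O(\delta q^3).$$
So $v$ lies in at most $\eta^{50}q$ bad edges.

Now fix $b=\lfloor\eta^{20}\Psi\rfloor+1$ edges forming a hypergraph of maximum degree at most $\eta^{50}q$. Apply Lemma \ref{conc} to $\pm\sum N_e$, with $\|w\|_2^2\le k\eta^{50}q^2b$. The probability that all these edges are bad, with the same sign, is at most $\exp\{-\eta^{-40}b\}$. By a union bound we may assume that there is no such set. This leaves at most $(\delta+2\eta^{20})\Psi$ bad edges.

$T_c$: Fix $b$ disjoint pairs. There are $N=\Theta(nb)$ ways to choose a vertex $v$ and one of these pairs contained in $Q_v$. Under $\nu_0$, the number of holes among the corresponding $2N$ entries is a sum of independent hypergeometric variables with mean at least $1.9\theta N$. Any $j$ of the $N$ choices all carry two holes with probability $O(\theta)^{2j}$. So, apart from an event of probability $e^{-\Omega(\theta N)}$, there are at least $\theta N$ holes and at most $\theta N/4$ double holes. In this case $\sum|W|\ge\theta N/2$, and the pairs are not all thin.

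The bound $e^{-\Omega(\theta nb)}$ absorbs the $q^{2b}$ choices of pairs, and the factor $k^q$ lost in passing to $\nu$. So we may assume that every matching of thin pairs has size $O(\Psi/(\theta n))$, and this implies $T_c$.
\proofend

\noindent{\bf Part 2:} Removing defects.

A {\em swap} at $v$ interchanges a used colour and a hole at $v$. It forces us to uncolour at most one edge, so it changes the cost by $O(1)$.

\begin{lemma}\label{rebal}
Let $C^*$ differ from a typical state in at most $q^4$ rows. Suppose that its count vector is a sum of $t$ vectors of the form $\one_c-\one_{c'}$; this always holds with some $t\le kq$. Then $C^*$ can be balanced by at most $3kt$ swaps. They can be made at vertices whose distance in $G$ from each other, and from any prescribed set of at most $q^4$ vertices, is at least 4.
\end{lemma}
\proofstart
In the typical state, a colour $c$ lies in $\Omega(n)$ sets $Q_v$, and in each of them at least $\theta q/2$ colours have the opposite status. So $\sum_{c'}|W_{cc'}|=\Omega(\theta nq)$, and $c$ lies in $\Omega(\theta q)$ thick pairs. By $T_c$ and Lemma \ref{apriori} at most $\delta q^2$ pairs are thin. Hence any two colours are joined by a walk of three thick pairs. For a thick pair $\{c,c'\}$, one of the two directions of swap is available at $\theta n/(2\log n)$ or more vertices. Making one or $k-1$ such swaps changes the count vector by whichever of $\pm(\one_c-\one_{c'})$ we wish. We may assume that $t\le kq$, and then only $q^{O(1)}$ vertices have to be avoided.
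\proofend

Let $D=\E_\pi\log(g/\mu)$ be the entropy of $\pi$ relative to $\nu$.
\begin{lemma}\label{def}
(a) $|\log(1+x_e)|=O(m)$ for all $e\in R$. \quad (b) $\Psi\le2D+\negl$.
\end{lemma}
\proofstart
(a) In a typical balanced state, create a common hole on $e$ by at most $k$ swaps, and rebalance away from $e$. This multiplies $g$ by at least $e^{-O(m)}$, and each resulting state arises in $n^{O(1)}$ ways. So $\E_\pi N_e\ge e^{-O(m)}$. In the other direction, $1+x_e\le2\theta^{-k}$.

(b) A defect $e$ which is not bad has a common hole $c$. Each $v\in e$ has a colour in $C_v$ which appears on no edge at $v$. We {\em repair} $e$ by swapping these colours with $c$ and colouring $e$ with $c$. Disjoint defects can be repaired together.

Consider a typical balanced state with $t_0$ bad edges, and an optimal partial colouring with $t>10k^2t_0$ defects. There are three possibilities.

If $t\ge q^3$, there are $\lceil q^{3/2}\rceil$ disjoint defects which are not bad. Repair them, and rebalance with $O(q)$ swaps. The cost falls by at least $q^{3/2}/2$.

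If $t<q^3$ and some defect which is not bad meets another defect, repair it. This saves more than $10k^2$. Rebalance with at most $3k^2$ swaps far from each other and from all defects. Each of them costs at most 1.

Otherwise the defects which are not bad are disjoint, and we repair them all. At most $t_0$ defects remain, and coloured edges contribute nothing to the count vector. So this vector is a sum of at most $kt_0$ vectors $\one_c-\one_{c'}$. Rebalancing far from all defects, we lower the cost by at least $t-t_0-3k^2t_0\ge t/2$.

In every case there is an integer $j\ge1$ such that $O(j)$ swaps lead to a balanced state whose cost is lower by at least $j$. The $\pi$-probability of such states is at most $\sum_jn^{O(j)}e^{-mj}=\negl$. By $T_b$, $\E_\pi\cost=O(\eta^{10}\Psi)+\negl$. Finally, $D=\Psi-m\E_\pi\cost$.
\proofend

\noindent{\bf Part 3:} Two colours.

Fix a state $C$ and a pair $\{c,c'\}$. Let $X\subseteq W$ be the set of vertices of $W$ at which $c$ is used. For $U\subseteq W$, let $C^U$ be the result of swapping $c$ and $c'$ at the vertices of $U$. The states $C^U$ form the {\em fibre} of $C$. They share the same $W$, and through $X$ we identify them with the subsets of $W$.

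We call $U$ an {\em exchange} if it consists of one vertex of $X$ and one of $W\setminus X$. We call it a {\em flip} if it consists of $k$ vertices of $X$, or of $k$ vertices of $W\setminus X$. Exchanges and flips are {\em moves}. They preserve balance. Let
$$I_1=\frac1{q\mu}\E_\nu\sum_{\{c,c'\}\ {\rm thick}}\ \sum_{{\rm moves}\ U}|W|^{1-|U|}\,|g(C)-g(C^U)| .$$
The quantity $\sigma$ controls only the very few flips which are edges of $L$. The next lemma will let us pass from those to all moves.

\begin{lemma}\label{shift}
Let $1\le i\le k-1$, and let $h_z$, $z\in W$, be real functions on the subsets of $W$. For $v\in V$ and $Y\subseteq W$ put
$$S_v(Y)=\sum_Zt_L(v,Z)\,h_{z_i}(Y\setminus\{z_1,\ldots,z_{i-1}\}),$$
where $Z=(z_1,\ldots,z_{k-1})$ runs over tuples of distinct elements of $Y$. Then
$$\sum_{v,Y}S_v(Y)^2\le O(\xi^2)\sum_{z,Y}h_z(Y)^2 .$$
\end{lemma}
\proofstart
Assign the elements of $W$ independently and uniformly to parts $W_1,\ldots,W_{k-1}$. Let $S'_v$ be the sum restricted to the tuples with $z_j\in W_j$ for all $j$. Then $S_v=(k-1)^{k-1}\E S_v'$, so by convexity it is enough to treat $S'_v$ for a fixed partition.

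Put $W'=W_1\cup\cdots\cup W_{i-1}$ and fix $Y\setminus W'$. The conditions on $z_i,\ldots,z_{k-1}$ now say that they lie in fixed sets. Regard $Y\cap W'$ as a point of ${\mathbb Z}^{W'}$, and extend each $h_z$ by zero outside $\{0,1\}^{W'}$. The conditions $z_j\in Y$, $j<i$, can then be dropped. The resulting formula extends $S_v'$ to ${\mathbb Z}^{W'}$ as a linear combination of translates of the $h_z$.

At a point $\zeta$ of the dual torus we have $\widehat{S'_v}(\zeta)=t_L(\one_v,x_1,\ldots,x_{k-1})$. Here $x_i$ is a restriction of the vector $(\widehat{h_z}(\zeta))_z$, and all entries of the other $x_j$ have modulus at most 1. By (\ref{mix}) and the symmetry of $t_L$, we get $\sum_v|\widehat{S'_v}(\zeta)|^2\le\xi^2\sum_z|\widehat{h_z}(\zeta)|^2$. Apply Parseval's identity and sum over $Y\setminus W'$.
\proofend

\begin{lemma}\label{I1}
$I_1\le O(\theta\log^{k-1}n)\,\sigma+\eta\Psi+\negl$.
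\end{lemma}
\proofstart
Fix a fibre of a thick pair, put $w=|W|/n$, and let $f$ be a 0/1 function on the subsets of $W$. Let
$${\cal I}=\sum_X\sum_{{\rm moves}\ U}|W|^{1-|U|}|f(X)-f(X\triangle U)|,$$
and let ${\cal I}_{\rm ex}$ be the contribution of the exchanges. Let ${\cal E}$ be $1/d(L)$ times the sum of $|f(X)-f(X\triangle e)|$ over all $X$ and all flips $e\in L$. Let ${\cal B}$ count the pairs $(X,v)$ for which $f(X)=1$ and $(v,\{c,c'\})$ is bad at $X$. We claim that
\begin{equation}\label{cube}
{\cal I}=O(w^{1-k}{\cal E}+{\cal B}).
\end{equation}

Let $f_j(Y)$ be the mean of $f(Y\setminus Z)$ over the $j$-subsets $Z$ of $Y$. For $0\le j\le k-2$ put $h^j_z(Y)=f_j(Y-z)-f_{j+1}(Y)$ if $z\in Y$ and $|Y|\ge|W|/3$, and $h^j_z(Y)=0$ otherwise. Now $f_{j+1}(Y)$ is the mean of $f_j(Y-z')$ over $z'\in Y$. Match the $j$-subsets of $Y-z$ and $Y-z'$ by transposing $z$ and $z'$. The two arguments of $f$ are then equal, or differ by an exchange. A given exchange arises from at most $\binom{|W|}{j}$ subsets, so the Cauchy--Schwarz inequality gives
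\begin{equation}\label{grad}
\sum_{z,Y}h^j_z(Y)^2=O({\cal I}_{\rm ex}).
\end{equation}
From now on $Y$ ranges over the sets with $|Y|\ge2|W|/5$, $v$ over $W\setminus Y$, and $Z$ over the $(k-1)$-tuples of distinct elements of $Y$. We have the telescoping sum
\begin{equation}\label{tel}
f(Y\setminus Z)-f_{k-1}(Y)=\sum_{i=1}^{k-1}h^{k-1-i}_{z_i}(Y\setminus\{z_1,\ldots,z_{i-1}\}).
\end{equation}
Put $r(Y,v)=\sum_Zt_L(v,Z)(f(Y\setminus Z)-f_{k-1}(Y))$. By (\ref{grad}), (\ref{tel}) and Lemma \ref{shift},
$$\sum_{Y,v}r(Y,v)^2=O(\xi^2{\cal I}_{\rm ex}).$$
The left side of (\ref{tel}) has mean zero over $Z$, so $t_L$ may be replaced by $a_L$ in the definition of $r$. Writing $p=\sum_Za_L(v,Z)$, we obtain
$$p\,\bigl(f(Y+v)-f_{k-1}(Y)\bigr)=\sum_Za_L(v,Z)\bigl(f(Y+v)-f(Y\setminus Z)\bigr)+r(Y,v).$$
We use this to bound ${\cal N}=\sum_{Y,v}(f(Y+v)-f_{k-1}(Y))^2$. By Cauchy--Schwarz, the terms with $p\ge(w/3)^{k-1}$ contribute $O(w^{1-k}{\cal E}+\xi^2w^{2-2k}{\cal I}_{\rm ex})$. If $p<(w/3)^{k-1}$, then $(v,\{c,c'\})$ is bad at $Y+v$ and at every $Y\setminus Z$, since these sets have size at least $0.39wn$. Such a term is at most $f(Y+v)+f_{k-1}(Y)$, and together these terms contribute $O({\cal B})$. Hence
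\begin{equation}\label{N}
{\cal N}=O(w^{1-k}{\cal E}+{\cal B})+o({\cal I}_{\rm ex}).
\end{equation}

Consider the moves between two sets of size at least $0.45|W|$. An exchange joins some $Y+v$ to $Y+v'$. Comparing both values with $f_{k-1}(Y)$, we see that these exchanges contribute $O({\cal N})$ to ${\cal I}$. A flip joins some $Y+v$ to $Y\setminus Z$. By (\ref{grad}) and (\ref{tel}), these flips contribute $O({\cal N}+{\cal I}_{\rm ex})$. All other moves are handled by interchanging the roles of $c$ and $c'$. So (\ref{N}) gives first ${\cal I}_{\rm ex}=O(w^{1-k}{\cal E}+{\cal B})$, and then (\ref{cube}).

Apply (\ref{cube}) to the indicators of the sets $\{g\one_{\rm balanced}>y\}$, integrate over $y>0$, and sum over fibres and pairs. Using $T_a$, we get
$$I_1\le O\Bigl(\frac{\log n}{\theta}\Bigr)^{k-1}\frac{1}{q^2\mu}\,\E_\nu\sum_{e\in L}\sum_{c,c'}|g(C)-g(C^e)|+O(\delta^2\Psi)+\negl,$$
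where $c$ is used throughout $e$ and $c'$ is a common hole of $e$. Since $C-(e,c)=C^e-(e,c')$,
$$|g(C)-g(C^e)|\le s(C,e,c)+s(C^e,e,c').$$
The map $(C,c,c')\mapsto(C^e,c',c)$ is an involution, so the expectation above is at most $2\E_\nu\sum_eN_e\sum_cs(C,e,c)$. Here $N_e\le2\theta^kq$ unless $e$ is bad, and $s\le g$ always. By $T_b$ the expectation is therefore $O(q^2\mu)(\theta^k\sigma+\eta^{10}\Psi+\negl)$, and the lemma follows.
\proofend

\noindent{\bf Part 4:} Exposing the rows.

A single swap destroys balance, so we first average over some of the rows. Take a random ordering $v_1,\ldots,v_n$ of $V$, conditioned on the set $J$ of the last $q^2$ vertices being rich. This conditioning increases the means of non-negative quantities by a factor of at most $1+\negl$.

Let $g_i$ be the $\nu_0$-conditional expectation of the density $\pi/\nu_0$, given the rows $v_1,\ldots,v_i$. Put $\pi_i=g_i\nu_0$ and $n'=n-q^2$. Lemma \ref{class} gives $g_i\le2e^\Psi$ whenever $\{v_{i+1},\ldots,v_n\}$ is rich, so the state is then \qs\ typical under $\pi_i$. Define
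$$I_2=\frac1q\,\E\sum_{i\le n'}\sum_{\{c,c'\}}\E_0|g_i(C)-g_i(C^{v_i})|,\qquad I_3=\frac1\mu\,\E|g(C)-g(C')| .$$
In $I_2$ we put $C^{v}=C$ if $v\notin W_{cc'}$. In $I_3$ the state $C$ has law $\nu$, and $C'$ is a uniformly random balanced state agreeing with $C$ outside $J$. Both quantities are averaged over the ordering.

\begin{lemma}\label{ent}
$D\le O(\log q)I_2+q^4I_3+\negl$.
\end{lemma}
\proofstart
Use the chain rule for relative entropy. By Lemma \ref{class}, the rows outside $J$ contribute
$$\E_0\,g_{n'}\log g_{n'}+\negl=\sum_{i\le n'}\E_0\,g_i\log(g_i/g_{i-1})+\negl,$$
and (\ref{LSI}) applies to each term. Given these rows, the rows of $J$ have at most $2^{q^3}$ possible values. For $0\le y\le2^{q^3}$ we have $y\log y-y+1\le q^3|y-1|$. So on average the rows of $J$ contribute at most $q^3I_3$.
\proofend

\begin{lemma}\label{I2}
$I_2\le O(m^{k+1})I_1+O(\Psi/\log n)+\negl$.
\end{lemma}
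\proofstart
Let $\Omega$ consist of the subsets of an $m$-set whose size lies in a given residue class modulo $k$. For a function $f$ on $\Omega$ with mean $\bar f$, we first show that
\begin{equation}\label{small}
\sum_{x\in\Omega}|f(x)-\bar f|\le O(m)\sum_{x\in\Omega}\ \sum_{{\rm moves}\ U}|f(x)-f(x\triangle U)| .
\end{equation}
Start at a uniform $x\in\Omega$. Walk by random flips to the most popular size, and then by a random shortest sequence of exchanges to an independent uniform set $x'$ of that size. By unimodality, a flip from size $j$ is made with probability at most $(m+1)\binom mj/|\Omega|$. At most $m$ exchanges are made. By symmetry, each particular move is thus used $O(m/|\Omega|)$ times in expectation. Since $\E|f(x)-\bar f|\le2\E|f(x)-f(x')|$, this proves (\ref{small}).

Fix $\{c,c'\}$ and $v=v_i$. The difference $g_i(C)-g_i(C^v)$ is the average of $g_n(C)-g_n(C^v)$ over the later rows. We split this average according to fibres. Only fibres with $v\in W$ matter.

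On a thin fibre we use $|g_n(C)-g_n(C^v)|\le g_n(C)+g_n(C^v)$. By $T_c$, the thin fibres contribute at most $\frac2q\E_\pi\sum_{\rm thin}|W|=O(\Psi/\log n)+\negl$ to $I_2$.

On a thick fibre let $J'$ consist of the last $m-1$ vertices of $W$. The event $J'\not\subseteq J$ has negligible probability, and there we use the same crude bound. Otherwise divide the fibre into subcubes by fixing the rows outside $J'+v$. The balanced states of a subcube, if there are any, form a set $\Omega$ as above. The sets in $\Omega$ containing $v$ make up a proportion $1/2+\negl$ of it, as $m\ge\log^2n$. Hence, with $\bar g_n$ the mean of $g_n$ on $\Omega$,
$$\Bigl|\sum_{x\ni v}g_n(x)-\sum_{x\not\ni v}g_n(x)\Bigr|\le\sum_{x\in\Omega}|g_n(x)-\bar g_n|+\negl\cdot\sum_{x\in\Omega}g_n(x).$$
Apply (\ref{small}) and sum over subcubes and over $v\in W\setminus J'$. For a uniform ordering and a uniform $v\in W\setminus J'$, the set $J'+v$ is a uniform $m$-subset of $W$. So a move $U$ is counted with expected weight $O(m)\,|W|\,(m/|W|)^{|U|}=O(m^{k+1})|W|^{1-|U|}$, as required.
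\proofend

\begin{lemma}\label{I3}
$I_3\le n^{-1/20}(\Psi+I_1)+\negl$.
\end{lemma}
\proofstart
Since $I_3\le2$, we may assume that $\Psi\le n^{1/10}$. A {\em pattern} consists of two or three colours, one declared to be a hole and the rest to be used. Let $z$ be the $\nu_0$-expected number of vertices showing it. Then $z=\Omega(\theta n)$, and $z$ does not depend on which of the colours is the hole. A state is {\em flat} if every pattern is shown by $(1\pm n^{-1/3})z$ vertices. By Chernoff bounds, the other states have $\nu$-probability at most $e^{-n^{1/4}}=\mu\cdot\negl$. We may therefore ignore them.

For flat $C$ we construct a random walk of $O(q^3)$ moves from $C$ to $C'$. An {\em auxiliary} vertex is chosen uniformly among the untouched vertices outside $J$ which show the required pattern. To make a swap {\em with a partner} means to make the opposite swap simultaneously at a new auxiliary vertex. This is an exchange.
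\begin{enumerate}
\item Change the rows of $J$ one after another, each by a uniformly random shortest sequence of swaps. Make each swap with a partner.
\item View the swaps made in $J$ as arcs between colours. As $C$ and $C'$ are balanced, they form a circulation modulo $k$. Triangles generate all circulations. So by adding $O(q^2)$ directed triangles we can make the net number of arcs between any two colours divisible by $k$. Realize each triangle at a new auxiliary vertex by moving a hole around its three colours, again making each swap with a partner. This vertex ends as it began.
\item For each pair of colours, the net number of swaps made at partners is now divisible by $k$. Undo these swaps by exchanges and flips.
\end{enumerate}

Condition on $J$ and on the history of its rows. This fixes the schedule of the walk and the patterns of the auxiliary vertices at all times. Let $N$ be the total number of choices for the rows outside $J$. By Lemma \ref{class}, these rows of $C$ are uniform over $(1+\negl)k^{1-q}N$ possibilities.

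Suppose that a given step applies the move $U$ to the state $S$. Then $C$ is determined by $S$ and the list of auxiliary vertices. The state $S$ differs from a flat state in $O(q^3)$ rows. So each auxiliary vertex outside $U$ has at most $(1+2n^{-1/3})z$ possible identities, and every auxiliary vertex was chosen with probability at most $(1+2n^{-1/3})/z$. The probability of our event is thus $O(k^{q-1}N^{-1}(\theta n)^{-|U\setminus J|})$. It is zero unless the current rows of $J$ are those of $S$.

Given only $J$, the rows of $J$ in $C$ and $C'$ are distributed, up to a factor $1+\negl$, as two independent $\nu_0$-samples conditioned to have equal count vectors. Without this conditioning, symmetry shows that after a given number of swaps in a given row $v$, all values of the current rows are equally likely. They are also independent of the discarded copies of the rows of $J-v$. By Lemma \ref{class}, applied to those copies, the conditioning changes this law by a factor $1+\negl$. So the expected number of steps at which the rows of $J$ have a prescribed value is $O(q^3)$ times the $\nu_0$-probability of that value.

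Finally, $|U\cap J|\le1$, and a given vertex lies in $J$ with probability $O(q^2/n)$. Altogether the pair $(S,U)$ is used at most $q^{O(1)}n^{-|U|}\nu(S)$ times in expectation. All pairs of colours are thick along the walk. Hence $I_3\le q^{O(1)}I_1/n+\negl$.
\proofend

Recall that $\log q=O(\log\log n)$ and $\theta\le3(\log n)^{-6k}$. Combining Lemmas \ref{def}(b) and \ref{I1}--\ref{I3}, and moving the terms $o(\Psi)$ to the left, we arrive at
\begin{equation}\label{iso}
\Psi+I_1+I_2+n^{1/20}I_3\le O(\theta\log^{3k+2}n)\,\sigma+\negl\le\frac{\sigma}{\log^3n}+\negl .
\end{equation}

\noindent{\bf Part 5:} The terms $u$ and $u'$.

Call $(v,c)$ {\em bad} if $(v,\{c,c'\})$ is bad for every $c'\ne c$. A typical state has at most $3\delta^2\Psi$ bad pairs $(v,c)$. Let $\partial_{v,c}\Phi$ denote the change in $\Phi$ when the entry $(v,c)$ is turned from used to hole.

\begin{lemma}\label{cov}
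Let $\Phi$ be a sum of functions, each depending on one column. Suppose that there are numbers $b$ and $\omega,\Lambda\ge0$ such that $|\partial_{v,c}\Phi-b|\le\omega+\Lambda\one_{(v,c)\ {\rm bad}}$ in every state, for all $v$ and $c\in Q_v$. Then, averaging over the ordering,
$$\E\,|\E_{\pi_{n'}}\Phi-\E_0\Phi|\le O(\omega I_2)+\Lambda(\delta\Psi+\negl).$$
\end{lemma}
\proofstart
The difference equals $\sum_{i\le n'}\E_0(g_i-g_{i-1})\Phi$. Fix the rows before $v=v_i$, and let $h_c$ indicate that $c$ is a hole at $v$. The number of holes at $v$ is fixed. So the average of $\Phi$ over the later rows is a constant plus $\sum_{c\in Q_v}b_ch_c$, where $b_c$ is the conditional mean of $\partial_{v,c}\Phi-b$ given the earlier rows. Taking expectations over row $v$,
$$\E(g_i-g_{i-1})h_c=\frac1{|Q_v|}\sum_{c'\in Q_v}\E\,g_i(h_c-h_{c'}).$$
Each term of the sum has modulus at most $\E|g_i(C)-g_i(C^v)|$, and also at most $g_{i-1}$. We use the first bound for the part $\omega$ of $|b_c|$, which gives $O(\omega I_2)$ in total. We use the second bound for the remaining part. It gives $\Lambda$ times the $\pi_{i-1}$-expected number of bad pairs $(v_i,c)$. In a uniform ordering, $v_i$ is uniform among the $n-i+1$ remaining vertices. So these terms add up to $O(\Lambda)\sum_i(\delta^2\Psi+\negl)/(n-i+1)\le\Lambda(\delta\Psi+\negl)$.
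\proofend

We also need to pass from $\pi_{n'}$ to $\pi$. Let $\Phi$ be a linear combination of the $N_e$ and $N'_e$ with coefficients of modulus at most $q$. Then
\begin{equation}\label{last}
\E\,|\E_\pi\Phi-\E_{\pi_{n'}}\Phi|\le q^{O(1)}I_3+\negl .
\end{equation}
Indeed, only the at most $q^3$ edges meeting $J$ matter. Resampling the rows of $J$ subject to balance moves $\pi$ by at most $I_3$ in total variation, on average. After this resampling, by Lemma \ref{class}, any $k$ rows of $J$ have their $\nu_0$-law up to a factor $1+\negl$, given the rows outside $J$.

First take
$$\Phi_0=nq\Bigl(\frac1{|R|}\sum_{e\in R}\frac{N_e}{\E_\nu N_e}-\frac1{|L|}\sum_{e\in L}\frac{N'_e}{\E_\nu N'_e}\Bigr).$$
Then $\E_0\Phi_0=\negl$, and $\partial_{v,c}\Phi_0=O(\theta^{-k})$ always. Recall that $y_c$ is the proportion of vertices at which $c$ is a hole. If $(v,c)$ is not bad, then
$$\partial_{v,c}\Phi_0=k\theta^{-k}y_c^{k-1}+k\beta^{-k}(\alpha-y_c)^{k-1}+O(\delta\theta^{-k})=\phi'(y_c)+b+O(\delta\theta^{-k}),$$
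where $b=k/\theta+k/\beta$ and
$$\phi(y)=(y/\theta)^k-((\alpha-y)/\beta)^k-b(y-\theta).$$
Since $x^k-1-k(x-1)\ge(x-1)^2$ for $x\ge0$, we have on $[0,1]$
$$\phi(y)\ge(\theta^{-2}-O(1))(y-\theta)^2\ge(y-\theta)^2 .$$
Put $M=n\sum_c\max\{\phi(y_c)-\delta^2,0\}$. Where $\phi(y)\le\delta^2$ we have $|y-\theta|\le\delta$, and so $\phi'(y)=O(\delta\theta^{-k})$. It follows that $\partial_{v,c}M=\phi'(y_c)+O(\delta\theta^{-k})$ in every state. Also $M\ge0$, and $\E_0M=\negl$ because \qs\ all $y_c=\theta\pm O(\xi)$ under $\nu_0$. Apply Lemma \ref{cov} to $\Phi_0-M$, with $\omega=O(\delta\theta^{-k})$ and $\Lambda=O(\theta^{-k})$, and apply (\ref{last}) to $\Phi_0$. We obtain
\begin{equation}\label{first}
nq\Bigl(\frac1{|R|}\sum_{e\in R}x_e-u'\Bigr)=\E_\pi\Phi_0\ge-\eta(I_2+\Psi)-q^{O(1)}I_3-\negl .
\end{equation}

Next take $\Phi=\sum_{e\in R}{\rm sign}(x_e)N_e/\E_\nu N_e$. Lemma \ref{cov}, with $\omega=O(\theta^{-k})$ and $b=\Lambda=0$, together with (\ref{last}) gives
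$$\sum_{e\in R}|x_e|\le O(\theta^{-k})I_2+q^{O(1)}I_3+\negl .$$
Moreover $|x_e|\le2\eta+2\theta^{-k}\pi(e\ \mbox{is bad})$. So by $T_b$, at most $\eta^8\Psi+\negl$ edges have $|x_e|>3\eta$. With Lemmas \ref{apriori} and \ref{def}(a) this shows that $|u|\le5\eta$. For the exceptional edges $x_e-\log(1+x_e)=O(\theta^{-k})$, and for the others it is at most $3\eta|x_e|$. Hence
\begin{equation}\label{second}
\sum_{e\in R}\bigl(x_e-\log(1+x_e)\bigr)\le I_2+\Psi+q^{O(1)}I_3+\negl .
\end{equation}

Both $|L|$ and $|R|$ are $\Theta(nq)$. So (\ref{iso}), (\ref{first}) and (\ref{second}) give $u-u'\ge-\sigma/(2|L|)-\negl$. Using (\ref{iso}) once more,
$$u-u'+\frac\sigma{|L|}\ge\frac{\sigma}{2|L|}-\negl\ge\frac{\log^2n}{|G|}\Psi-\negl .$$
Lemma \ref{drift}, and with it Theorem \ref{pal}, is now proved. \proofend

\section{Hypergraphs of arbitrary degree}\label{seclarge}
We now prove Theorem \ref{main}, with $C$ defined by $(\log n)^{-C}=\xi^{100}$. Let $H$ be $d$-regular.

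\medskip\noindent{\bf Case 1:} $d\le\xi^{-200}$.

Apply Theorem \ref{pal} with $G=H$ and $P_v=\Gamma=[d]$. These palettes are $(1,0)$-uniform, and they are balanced because $k$ divides $n$.

\medskip\noindent{\bf Case 2:} $d>\xi^{-200}$.

We cut $H$ into sparse pieces. They will not be regular, so we let neighbouring pieces share colours.
\begin{description}
\item[$B_1$:] Choose $s$ so that $r=d/2^s\in[\xi^{-100},2\xi^{-100}]$. Then $1\le s=O(\log n)$. Assign each edge of $H$ to a random vertex $x$ of the cube $\{0,1\}^s$, and call the resulting hypergraphs $G_x$. By Lemma \ref{basic}(b) and Chernoff bounds, we can assume that every $G_x$ is $\xi^{49}$-pseudo-random with degrees $r\pm\Lambda$, where $\Lambda=\lceil\sqrt r\log n\rceil$.

\item[$B_2$:] Partition $[d]$ into groups $\Gamma_{xy}$ of size $2r/s\pm1$, one for each edge $xy$ of the cube. The piece $G_x$ will be coloured from $\bigcup_y\Gamma_{xy}$, a set of $2r\pm s\le\xi^{-200}$ colours.

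\item[$B_3$:] For each $v$ choose integers $n_v(x,y)=|\Gamma_{xy}|/2\pm O(\Lambda)$ such that
$$n_v(x,y)+n_v(y,x)=|\Gamma_{xy}|,\qquad\sum_yn_v(x,y)=d_{G_x}(v).$$
To do so, first split every group as evenly as possible. The errors at the vertices of the cube sum to zero, and each has modulus at most $2\Lambda$. Any set $S$ of at most half the vertices of the cube has at least $|S|$ boundary edges. So by the Max-Flow Min-Cut theorem, the errors can be corrected by an integer flow of at most $2\Lambda$ on each edge.

\item[$B_4$:] The numbers $\sum_vn_v(x,y)$ form a circulation modulo $k$ on the cube, because $k$ divides both $n$ and $\sum_vd_{G_x}(v)$. By a theorem of Tutte \cite{Tu}, every circulation modulo $k$ is the reduction of an integer circulation with values in $(-k,k)$. Subtract such a circulation from $n_1$. The conditions of $B_3$ still hold, and now $k$ divides every sum $\sum_vn_v(x,y)$.

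\item[$B_5$:] Independently for each $v$ and each edge $xy$, put a random $n_v(x,y)$-subset of $\Gamma_{xy}$ into a palette $P^x_v$ and the rest of $\Gamma_{xy}$ into $P^y_v$. Each group is split in proportions $1/2\pm O(\xi^{49})$. The concentration argument of $A_2$ shows that \qs\ each $P^x$ is $(1/2,\xi^{21})$-uniform for $G_x$. Fix such an outcome.

\item[$B_6$:] Go through the colours $c_1,c_2,\ldots$ of each group $\Gamma_{xy}$. Make the number of palettes $P_v^x$ containing $c_i$ divisible by $k$, by interchanging $c_i$ and $c_{i+1}$ between $P^x_v$ and $P^y_v$ at fewer than $k$ vertices. About $n/4$ vertices are suitable, so we need never use a vertex twice within a group. The last colour is then correct by $B_4$, and the side of $y$ is correct because $k$ divides $n$. Every colour is moved at $O(1)$ vertices and every palette changes in $O(s)$ colours. So each $P^x$ is now balanced and $(1/2,\xi^{20})$-uniform.

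\item[$B_7$:] Colour each $G_x$ with the palettes $P^x$, by Theorem \ref{pal}.
\end{description}
For each $v$ the palettes $P^x_v$ partition $[d]$. Every colour therefore appears exactly once at every vertex of $H$, and the colour classes form a 1-factorization. \proofend

\section{Concluding remarks}
We have shown that a pseudo-random hypergraph, even of polylogarithmic degree, splits exactly into perfect matchings as soon as the two trivial necessary conditions hold. We made no attempt to optimize $C$. It seems plausible that Theorem \ref{main} remains true for a small constant $\e=\e(k)$, which would include hypergraphs of bounded degree. Our argument does not reach this, as it has to halve $\Psi$ about $\log n$ times and each halving consumes fresh colours.

In the terminology of \cite{FK} we have treated the type $\ell=k$ only. For $\ell<k$ the obstacle is Step $A_6$. The two halves would carry systems of paths, and the palettes do not record how the ends of these paths are paired, so their union need not be a single cycle. Exact Hamilton decompositions of equally sparse hypergraphs remain an attractive goal. So does a $k$-partite version of Theorem \ref{main}, which would give an orthogonal mate to every Latin square of small discrepancy.

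Finally, the proof finds a decomposition by intersecting two large families of palettes, and it gives no efficient algorithm. We do not know whether one exists in the sparse range.

\end{document}
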